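\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Global $C^{1,\alpha}$ regularity]{Global $C^{1,\alpha}$ regularity for complex Monge-Amp\`ere equations on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the solution of $\det(u_{i\bar j})=f$ with zero boundary values and smooth positive $f$, on a smooth bounded pseudoconvex domain, has a H\"older continuous gradient up to the boundary if and only if the domain has finite type and Levi corank at most one. We also treat measurable $f$, convex domains of finite type in all dimensions, and the pluricomplex Green function.
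\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $f\ge0$ be bounded and measurable. The Dirichlet problem
\begin{equation}\label{DP}
\begin{split}
\det(u_{i\bar j})&=f\quad\text{in }\Omega,\\
u&=0\quad\text{on }\p\Omega
\end{split}
\end{equation}
has a unique plurisubharmonic (psh) solution $u\in C(\overline\Omega)$ in the sense of Bedford and Taylor \cite{BT,B96,CP}. This paper is about the continuity of $Du$ at the boundary.

For the real Monge-Amp\`ere equation on uniformly convex domains, global $C^{1,\alpha}$ estimates are due to Savin and Zhang \cite{SZ} and to Caffarelli, Tang and Wang \cite{CTW}. Han, Liu and Zhou \cite{HLZ} extended them to planar domains whose curvature vanishes to finite order, and raised the problem of higher dimensions and anisotropic degeneracy. These works rely on the convexity of the solution.

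The complex equation contains the real one (see Remark \ref{rmk-real}). If $\Omega$ is strongly pseudoconvex and $f$ is smooth and positive, then $u\in C^\infty(\overline\Omega)$ by the theorem of Caffarelli, Kohn, Nirenberg and Spruck \cite{CKNS}. Huang and Zhang \cite{HZ} recently obtained the $C^{2,\alpha}$ version. On weakly pseudoconvex domains, B{\l}ocki \cite{B00a} proved interior smoothness in the convex case. The boundary theory on domains of finite type gives H\"older continuity of $u$ itself; see Li \cite{Li}, Baracco, Khanh, Pinton and Zampieri \cite{BKPZ}, and Banik and Bharali \cite{BB}. We know of no earlier theorem giving continuity of $Du$ at weakly pseudoconvex points when $f>0$.

Two known obstructions indicate what can be expected.

\begin{example}
If $f>0$ on $\overline\Omega$ and $u\in C^2(\overline\Omega)$, then by Hopf's lemma $u$ is a strictly psh defining function \cite{Guan}. So $C^2$ regularity fails as soon as the Levi form degenerates at one point.
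\end{example}

\begin{example}
On $\{|z|^4+|w|^2<1\}\subset\C^2$, the psh function $-(1-|w|^2)^{1/2}$ solves the homogeneous equation and has the real analytic boundary values $-|z|^2$, but it is not Lipschitz. Bharali and Masanta \cite{BM} showed that smooth boundary data can produce non-Lipschitz solutions on every finite type domain which is not strongly pseudoconvex, also when $f>0$. Thus the boundary data have to be restricted, as they are in \eqref{DP}.
\end{example}

\begin{definition}
The {\em type} of $p\in\p\Omega$ is the supremum of the normalised orders of contact of holomorphic curves with $\p\Omega$ at $p$ \cite{DA}. The domain has {\em finite type} if the types of its boundary points are bounded. It has {\em Levi corank at most one} if its Levi form has at most one zero eigenvalue at each boundary point.
\end{definition}

The corank condition is automatic in $\C^2$. The main result characterises the domains on which the global $C^{1,\alpha}$ estimate holds.

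\begin{theorem}\label{T1}
Let $f\in C^{1,1}(\overline\Omega)$ be positive, and let $u$ solve \eqref{DP}. Then $u\in C^{1,\alpha}(\overline\Omega)$ for some $\alpha\in(0,1)$ if and only if $\Omega$ has finite type and Levi corank at most one. In that case, if $k$ is the maximal type, then $\alpha$ can be chosen depending only on $n$ and $k$, and it cannot exceed $2/k$.
\end{theorem}

At the boundary, neither continuity nor positivity of $f$ is needed. We say that $u$ is {\em $C^{1,\alpha}$ on $\p\Omega$} if there are affine functions $L_p$ and a constant $C$ such that
\begin{equation}\label{bd}
|u(x)-L_p(x)|\le C|x-p|^{1+\alpha}\qquad\text{for all }p\in\p\Omega,\ x\in\overline\Omega.
\end{equation}

\begin{theorem}\label{T2}
Let $\Omega$ have type at most $k$ and Levi corank at most one. There is $\alpha=\alpha(n,k)\in(0,1)$ such that, for every measurable $f$ with $0\le f\le f_0$, the solution of \eqref{DP} satisfies \eqref{bd}. The constant $C$ depends only on $\Omega$, $f_0$ and a positive lower bound for $\int_\Omega f$. If moreover $f^{1/n}\in C^{1,\alpha}(\overline\Omega)$, then
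\[
\|u\|_{C^{1,\alpha}(\overline\Omega)}\le C,
\]
where $C$ depends also on $\|f^{1/n}\|_{C^{1,\alpha}(\overline\Omega)}$.
\end{theorem}

When the corank is larger, Theorem \ref{T1} shows that $f$ has to decay at the boundary. For convex domains we find the exact power, with no restriction on the anisotropy. Write $\delta(x)=\dist(x,\p\Omega)$. Let $\mathbf n_p$ be the inner unit normal and $T_p^c$ the complex tangent space at $p$, and put
\[
K_{p,h}=\{z\in T^c_p:\ p+h\mathbf n_p+\zeta z\in\overline\Omega\ \text{ for all }\zeta\in\C,\ |\zeta|\le1\}.
\]
Denote by $|K_{p,h}|$ its $(2n-2)$-dimensional volume. For $m\ge0$ and $\eta>0$, consider the condition
\begin{itemize}
\item[$(\mathcal V)$] $h^m|K_{p,h}|\le C_0h^{n-2+\eta}$ for all $p\in\p\Omega$ and all small $h>0$.
\end{itemize}

\begin{theorem}\label{T3}
Let $\Omega$ be convex and of type at most $k$. If $(\mathcal V)$ holds, then the conclusions of Theorem \ref{T2} hold for $0\le f\le f_0\delta^m$, with $\alpha=\alpha(n,k,\eta)$ and with $C$ depending also on $m,\eta$. Conversely, if \eqref{bd} holds for some $f\ge c\,\delta^m$ with $c>0$, then $(\mathcal V)$ holds with $\eta=\alpha$.
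\end{theorem}

\begin{example}
Let $\Omega=\{|z|^k+|w|^2<1\}\subset\C^{n-1}\times\C$ with $k$ even, and let $f=\delta^m$. Here $\sup_p|K_{p,h}|$ is comparable to $h^{2(n-1)/k}$. So $u$ is $C^{1,\alpha}$ on $\p\Omega$ for some $\alpha>0$ exactly when $m>n-2-2(n-1)/k$.
\end{example}

A related object is the pluricomplex Green function $g$ with pole $x_0\in\Omega$. Away from the pole, it is smooth up to the boundary on strongly convex domains \cite{Lem}, and $C^{1,1}$ up to the boundary on strongly pseudoconvex ones \cite{Guan,B00b}. On convex domains of finite type, Arosio, Bracci and Fiacchi \cite{ABF} proved that its normal derivative exists.

\begin{theorem}\label{T4}
Let $\Omega$ have type at most $k$, and be either convex or of Levi corank at most one. Then $g\in C^{1,\alpha}_{\rm loc}(\overline\Omega\setminus\{x_0\})$ for some $\alpha=\alpha(n,k)>0$. In particular, this holds on every pseudoconvex domain of finite type in $\C^2$.
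\end{theorem}

\begin{remark}
As in Krylov's boundary estimate \cite{Kry}, we show that the oscillation of $u/\delta$ decays. No Harnack inequality is available for this, and two facts replace it. First, against small test functions, the rescaled error behaves like a harmonic function of the complex normal variable (Lemma \ref{L-lin}). Its use resembles De Silva's partial Harnack inequality \cite{DS}. Second, an anisotropic H\"older estimate passes from each scale to the next with a contracting constant (Lemma \ref{L-hol}). This controls the complex tangential directions. The barriers are built from psh weights in the manner of Catlin \cite{Ca84,Ca89} and Forn{\ae}ss and Sibony \cite{FS}. The method does not give the best exponent $\alpha$, and Theorem \ref{T4} is left open for general domains of finite type.
\end{remark}

\begin{remark}\label{rmk-real}
If $v$ solves a real Monge-Amp\`ere equation in a bounded convex domain of $\R^n$, then $v(\log|z_1|,\dots,\log|z_n|)$ solves a complex one in a Reinhardt domain, whose Levi form corresponds to the second fundamental form. Theorem \ref{T1} therefore applies to the real equation too. It shows that the estimate of \cite{HLZ} cannot extend to the boundary $x_n=|x'|^k$, with $n\ge3$ and $k\ge4$ even, when $f$ is smooth and positive.
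\end{remark}

Section \ref{S2} collects the tools from pluripotential theory and the local geometry. In Section \ref{S3} we construct barriers. Section \ref{S4} contains the boundary and global estimates. The converse statements are proved in Section \ref{S5}, and the Green function is treated in Section \ref{S6}. The geometric lemma of Section \ref{S2} is proved in the appendix.

\section{Preliminaries}\label{S2}

We write $H[v]=(v_{i\bar j})$, and $H[v](\xi)$ for the corresponding Hermitian form. The Bedford--Taylor measure $\MA(v)$ is normalised to have density $\det H[v]$ for smooth $v$. Let $G\subset\C^n$ be bounded and open, and let $U,\Phi\in C(\overline G)$ be psh in $G$. We use three known facts.
\begin{itemize}
\item[(F1)] If $\Phi\le U$ on $\p G$ and $\MA(\Phi)\ge\MA(U)$ in $G$, then $\Phi\le U$ in $G$ \cite{BT}.
\item[(F2)] For continuous $\psi\ge0$, one has $\MA(U)\ge\psi^n$ if and only if $\sum b^{i\bar j}U_{i\bar j}\ge n(\det b)^{1/n}\psi$ in the sense of distributions for all constant positive Hermitian matrices $b$ \cite{B96,EGZ}.
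\item[(F3)] If $\Omega$ is a ball $B_L$, the solution of \eqref{DP} satisfies $|u|\le C(n,L)\|f\|_{L^2}^{1/n}$ \cite{CP}.
\end{itemize}

The next lemma is a form of a known stability estimate; compare \cite{GKZ}.

\begin{lemma}\label{L-stab}
Suppose that $G\subset B_L$, $\Phi\le U$ on $\p G$, and $\MA(U)\le\Lambda^n$. Then
\[
\sup_G(\Phi-U)\le C(n,L)\big(\Lambda^{2n}\|(\Phi-U)_+\|_{L^1(G)}\big)^{1/(2n+1)}.
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ let $E=\{\Phi>U+\lambda\}$, and let $\psi$ solve \eqref{DP} in $B_L$ with $f=\mathbf 1_E$. By (F1), $\Phi-\lambda+\Lambda\psi\le U$ in $E$. By (F3), $\Phi-U\le\lambda+C\Lambda|E|^{1/(2n)}$. Now use $|E|\le\lambda^{-1}\|(\Phi-U)_+\|_{L^1}$ and optimise in $\lambda$.
\end{proof}

\begin{lemma}\label{L-tr}
Let $G$ be a bounded Lipschitz domain and $v$ a bounded subharmonic function in $G$. For $|e|\le1$,
\[
\int_{G\cap(G-e)}|v(x+e)-v(x)|\,dx\le C|e|^{1/2}\sup_G|v|,
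\]
where $C$ depends only on $n$ and on the diameter and Lipschitz character of $G$.
\end{lemma}

\begin{proof}
Assume $|v|\le1$ and put $r=|e|^{1/2}$. The points within distance $3r$ of $\p G$ contribute at most $Cr$. Caccioppoli's inequality for $v+1$ gives $\|Dv\|_{L^2}\le C/r$ on $\{\dist(\cdot,\p G)>2r\}$. So the other points contribute at most $C|e|/r$.
\end{proof}

Together these lemmas will produce the exponent
\[
\gamma=\frac1{4n+2}.
\]

A {\em chart} at $p\in\p\Omega$ is a system of coordinates $x=(z,w)\in\C^{n-1}\times\C$, $w=s+it$, centred at $p$ and given by a polynomial automorphism of $\C^n$, in which locally
\[
\Omega=\{s>F(z,t)\},\qquad F(0)=0,\quad DF(0)=0.
\]
Its Jacobian is constant. We put
\[
d=s-F(z,t),\qquad P(z)=F(z,0).
\]
Thus $|F-P|\le C_\Omega|t|(|z|+|t|)$. A constant is called {\em universal} if it depends only on $n$ and $k$. We may assume that the bound $k$ for the type is even.

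The following lemma describes the polydiscs of Catlin \cite{Ca89}, Cho \cite{Cho} and McNeal \cite{Mc} in the form that we need. It is proved in the appendix.

\begin{lemma}\label{L-geo}
Let $\Omega$ have type at most $k$, and be either convex or of Levi corank at most one. At each $p\in\p\Omega$ there is a chart which, together with its inverse, has degree and coefficients bounded independently of $p$. For small $h>0$ there are invertible complex linear maps $A_h$ of $\C^{n-1}$ such that, with $P_h(Z)=h^{-1}P(A_hZ)$, the following hold uniformly in $p$.
\begin{itemize}
\item[$(i)$] $\|A_h\|\le C_\Omega h^{1/k}$ and $\|A_h^{-1}\|\le C_\Omega h^{-1/2}$.
\item[$(ii)$] $\|A_h^{-1}A_{\theta h}\|\le C\theta^{1/k}$ and $\|A_{\theta h}^{-1}A_h\|\le C\theta^{-1}$ for $0<\theta\le1$, with $C$ universal.
\item[$(iii)$] On each ball $B_L$, $\|P_h\|_{C^2}\le C(n,k,L)$ for small $h$, and $H[P_h]\ge-o(1)I$ as $h\to0$.
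\item[$(iv)$] For every $N$ there is $C_N=C(n,k,N)$ such that, for each sufficiently small $h$, some smooth $\lambda:B_2\to[0,1]$ satisfies $H[\lambda+C_NP_h]\ge NI$.
\item[$(v)$] In the corank one case, $|\det A_h|^2\le C_\Omega h^{n-2+2/k}$. In the convex case, $|\det A_h|^2$ is comparable to $|K_{p,h}|$.
\end{itemize}
\end{lemma}

In these charts $d$ is comparable to $\delta$. We write $D_h=\{|A_h^{-1}z|\le1\}$. In Sections \ref{S3} and \ref{S4}, $\Omega$ is as in Lemma \ref{L-geo}, and we assume that for some $m\ge0$ and $\eta>0$,
\begin{equation}\label{vol}
h^m|\det A_h|^2\le C_\Omega h^{n-2+\eta}.
\end{equation}
By $(v)$, this holds with $m=0$ and $\eta=2/k$ in Theorem \ref{T2}, and it is condition $(\mathcal V)$ in Theorem \ref{T3}.

\section{Barrier functions}\label{S3}

Fix $p\in\p\Omega$ and work in its chart. All estimates will be uniform in $p$. We first subtract from $P$ a function which has size $h$ on $\p D_h$, in such a way that the difference is psh.

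\begin{lemma}\label{L-bump}
There are $h_0=h_0(\Omega)>0$ and a continuous function $\beta\ge0$ on $D_{h_0}$ such that $P-\beta$ is psh. For $z\in D_{h_0}$ and $h\le h_0$, with universal constants $c$ and $C$,
\begin{itemize}
\item[$(a)$] $\beta(z)\le Ch$ if $|A_h^{-1}z|\le1$, and $\beta(z)\ge ch$ if $|A_h^{-1}z|\ge\frac12$;
\item[$(b)$] $|P(z)|\le C\beta(z)$, and $|P(z+A_h\xi)-P(z)|\le C(h+\beta(z))|\xi|$ for $|\xi|\le1$.
\end{itemize}
Moreover, $c_\Omega|z|^k\le\beta(z)\le C_\Omega|z|^2$.
\end{lemma}

\begin{proof}
Choose a universal $\theta_0<1$ such that $\|A_h^{-1}A_{\theta h}\|\le\frac14$ for $\theta\le\theta_0$. Put $h_j=\theta_0^jh_0$ and $Z_j=A_{h_j}^{-1}z$. Then $4|Z_j|\le|Z_{j+1}|\le C|Z_j|$. Hence, for a universal $c_1>0$, every $z\in D_{h_0}\setminus\{0\}$ has an index $j=j(z)$ with $c_1\le|Z_j|\le1$.

Fix a cut-off function $\chi$, equal to $1$ on $\{c_1\le|Z|\le1\}$ and supported in $\{c_1/2<|Z|<2\}$. For $N$ to be chosen, let $\lambda_i$ be given by Lemma \ref{L-geo}$(iv)$ with $h=h_i$, and define
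\[
b(z)=\sum_{i\ge0}h_i\,\chi(Z_i)^2\big(3-e^{\lambda_i(Z_i)}\big).
\]
Near $z$, only the terms with $|i-j|\le C$ occur. So $b(z)$ is comparable to $h_j$. For $0\le\lambda\le1$, the Cauchy--Schwarz inequality gives
\begin{align*}
H[\chi^2(e^\lambda-3)](\xi)&\ge\chi^2e^\lambda\big(H[\lambda](\xi)+|\p\lambda(\xi)|^2\big)-C\chi|\p\lambda(\xi)||\xi|-C|\xi|^2\\
&\ge\chi^2e^\lambda H[\lambda](\xi)-C|\xi|^2.
\end{align*}
Therefore
\[
H[-b](\xi)\ge(N-C)h_j|A_{h_j}^{-1}\xi|^2-C_N\Big(\sum_i\chi(Z_i)^2e^{\lambda_i}\Big)H[P](\xi),
\]
with $C$ independent of $N$. Take $N=C+1$, and let $L$ be a universal upper bound for $C_N\sum_i\chi(Z_i)^2e^{\lambda_i}$. By Lemma \ref{L-geo}$(iii)$, $H[P](\xi)\ge-o(1)h_j|A_{h_j}^{-1}\xi|^2$ at $z$. Thus $H[LP-b]\ge0$ away from $0$, provided $h_0$ is small. With $\beta=b/L$, the function $P-\beta$ is continuous and psh away from a point, hence psh.

Since $\beta(z)$ is comparable to $h_j$, statement $(a)$ follows from Lemma \ref{L-geo}$(ii)$, and the last statement from $(i)$. Statement $(b)$ follows from $(ii)$ and the $C^1$ bounds for $P_{h_j}$ and $P_{\max\{h,h_j\}}$.
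\end{proof}

\begin{lemma}\label{L-lip}
Let $u$ be psh in $\Omega\cap B_{r_0}$ and continuous on its closure. Suppose that $u=0$ on $\p\Omega$, $|u|\le\Lambda$ and $\MA(u)\le\Lambda d^m$. Then $u(x)\ge-C|x|$, where $C$ depends only on $\Omega,m,\eta,r_0$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $\mu=\min\{\frac1k,\frac\eta{n+2}\}$, and define
\[
\Phi=P-\beta-s+\frac{1+\mu}{\mu}|s|^{1+\mu}-|w|^{1+\mu},\qquad \mathcal N=d+\beta+|w|^{1+\mu}.
\]
The Laplacian of $\Phi$ in $w$ is $(1+\mu)^2(|s|^{\mu-1}-|w|^{\mu-1})\ge0$. So $\Phi$ is psh. In $\overline\Omega$ near $0$ we have
\[
|F-P|\le C\mathcal N^{\frac1{1+\mu}+\frac1k},\qquad |s|\le d+|F|\le C\mathcal N,
\]
and $\frac1{1+\mu}+\frac1k>1$. Hence $\frac12\mathcal N\le-\Phi\le2\mathcal N$ in $\overline\Omega\cap B_r$ for some small $r<r_0$.

Next we gain strict plurisubharmonicity. For small $h$, put $E_h=|A_h^{-1}z|^2+h^{2\mu-2}|w|^2$. On $\{\Phi>-5h\}\subset\Omega\cap B_r$ we have $\mathcal N\le10h$. By Lemma \ref{L-bump}$(a)$, there is a universal $c>0$ with $cE_h\le\frac12$ on this set. Define
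\[
\Phi_h=\begin{cases}\max\{3\Phi,\ 2\Phi-h+chE_h,\ \Phi-4h\}&\text{where }\Phi>-5h,\\ \Phi-4h&\text{where }\Phi<-4h.\end{cases}
\]
The two formulas agree on the overlap. So $\Phi_h$ is psh in $\Omega\cap B_r$, and $3\Phi\le\Phi_h\le\Phi$. On the shell $\{h<-\Phi<3h\}$ the middle entry is the largest. There, by \eqref{vol},
\[
\MA(h^\mu\Phi_h)\ge c\,h^{n-2+(n+2)\mu}|\det A_h|^{-2}\ge c\,h^m\ge c\,d^m.
\]
Fix a small $h_*$, and let $\Psi=\sum h^\mu\Phi_h$, summed over $h=2^{-j}h_*$, $j\ge0$. Then $\Psi$ is psh, $C\Phi\le\Psi\le c\,\Phi$, and $\MA(\Psi)\ge c\,d^m$ on $G=\{x\in\Omega\cap B_r:\Phi>-2h_*\}$, which is relatively compact in $B_r$. By (F1), $u\ge C\Psi\ge-C|x|$ in $G$. Outside $G$ the estimate follows from $|u|\le\Lambda$.
\end{proof}

\begin{lemma}\label{L-init}
Let $u$ solve \eqref{DP} with $0\le f\le f_0\delta^m$ and $\int_\Omega f>0$. Then
\[
c\,\delta\le-u\le C\delta\quad\text{in }\Omega,\qquad \|u\|_{C^\gamma(\overline\Omega)}\le C,
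\]
where $c,C>0$ depend only on $\Omega,m,\eta,f_0$ and a lower bound for $\int_\Omega f$.
\end{lemma}

\begin{proof}
Comparison with a quadratic polynomial bounds $u$. Lemma \ref{L-lip} at the nearest boundary point then gives $-u\le C\delta$. Hence $u(\cdot+e)-C|e|\le u$ on the boundary of $\Omega\cap(\Omega-e)$, and Lemmas \ref{L-stab} and \ref{L-tr} give $u(\cdot+e)-u\le C|e|^\gamma$. By the Chern--Levine--Nirenberg inequality, $\sup|u|\ge c$. Thus $u\le-c/2$ on a ball of fixed radius, and Hopf's lemma gives $-u\ge c\,\delta$.
\end{proof}

\section{Proof of the regularity estimates}\label{S4}

\subsection{Boundary $C^{1,\alpha}$ estimates}
We continue to work in the chart at $p$.

\begin{theorem}\label{T-loc}
Let $a_0\in(0,1)$. There is $\alpha=\alpha(n,k,\eta,a_0)\in(0,1)$ with the following property. Suppose that $u$ is psh in $\Omega\cap B_{r_0}$ and satisfies there
\begin{equation}\label{hyp}
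a_0d\le-u\le d,\qquad\MA(u)\le\Lambda d^m,\qquad[u]_{C^\gamma}\le\Lambda.
\end{equation}
Then $|u+ad|\le C|x|^{1+\alpha}$ for some $a\in[a_0,1]$, where $C$ depends only on $\Omega,m,\eta,a_0,r_0,\Lambda$.
\end{theorem}

The proof is an iteration based on three lemmas. Put $\alpha_0=\min\{\frac1{2k},\frac\eta{2n}\}$. For a small length $\ell$ and a number $\omega\in(0,1]$, set
\[
h=\omega\ell,\qquad\cR=\cR(\ell,\omega)=\{z\in D_h,\ |t|\le\ell,\ 0\le d\le\ell\}.
\]
The number $\omega$ will bound the oscillation of $u/d$ in the box $\cR$, up to a small error. Note that it also determines the width of the box. For a vector $e=(e_z,e_s+ie_t)$ define
\[
\|e\|=|A_h^{-1}e_z|+\frac{|e_s|}{h}+\frac{|e_t|}{\ell}.
\]
We shall propagate the following two conditions, in which $a\in[a_0,1]$ and $\eps\in(0,1)$:
\begin{align}
|u+ad|&\le\omega d+\eps h&&\text{in }\cR,\label{H1}\\
|u(x)-u(y)|&\le Mh\|x-y\|^\gamma&&\text{for }x,y\in\cR,\ \|x-y\|\le1.\label{H2}
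\end{align}

In the three lemmas we assume $\ell^{\alpha_0}\le\omega\le1$. The constants $c,C$ depend only on $n,k,a_0$. The symbol $o(1)$ denotes a quantity which tends to zero with $\ell$. Its rate, like the meaning of ``small $\ell$'', may depend on all the data in Theorem \ref{T-loc}, but not on $p$, $\omega$ or $a$.

Introduce the holomorphic variables $Z=A_h^{-1}z$, $W=S+iT=w/\ell$, and the functions
\[
\tilde F=\frac Fh,\qquad\sigma=\frac d\ell=S-\omega\tilde F,\qquad\hat\sigma=S-\omega P_h(Z),\qquad U=\frac uh,\qquad q=U+\frac a\omega\sigma.
\]
Then $\cR=\{|Z|\le1,\ |T|\le1,\ 0\le\sigma\le1\}$, and \eqref{H1} reads $|q|\le\sigma+\eps$. By Lemma \ref{L-geo}$(i)$, $\|\tilde F-P_h\|_{C^1(\cR)}\le C_\Omega\ell^{1/k}/\omega$. Hence
\begin{equation}\label{err1}
\|\tilde F-P_h\|_{C^1(\cR)}=o(1),\qquad\frac{\sigma-\hat\sigma}{\omega}=o(1).
\end{equation}
In particular, in the new variables $\cR$ has bounded diameter and Lipschitz character. Since $|\det A_h|\le C|\det A_\ell|$, condition \eqref{vol} gives, in the new variables,
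\begin{equation}\label{err2}
\MA(U)\le\Lambda\ell^{m+2}|\det A_h|^2h^{-n}\le C_\Omega\Lambda\,\ell^\eta\omega^{-n}=o(1)\quad\text{in }\cR.
\end{equation}

\begin{lemma}\label{L-hol}
There are $\theta_1\in(0,1)$ and $M_1\ge1$, depending only on $n,k,a_0$, with the following property. Let $\eps\le\theta\le\theta_1$ and $\frac12\le\nu\le1$, and let $\ell$ be small depending on $\theta$ but not on $M$. If \eqref{H1} and \eqref{H2} hold for $(\ell,\omega)$, then \eqref{H2} holds for $(\theta\ell,\nu\omega)$ with the constant $\frac12(M+M_1)$.
\end{lemma}

\begin{proof}
Let $\cR'$, $h'=\nu\theta h$ and $\|\cdot\|'$ correspond to $(\theta\ell,\nu\omega)$, and put $\tilde\beta=\beta/h$. Choose $\eps_1=o(1)$ with $H[P_h]\ge-\eps_1I$. For a small constant $c_2>0$, define
\[
\underline U=-\Big(\frac a\omega+3\Big)\hat\sigma-a\tilde\beta+c_2\re W^2+3\eps_1|Z|^2-3\theta.
\]
Up to a pluriharmonic function, $\underline U$ equals $a(P_h-\tilde\beta)+3\omega P_h+3\eps_1|Z|^2$. So it is psh. By \eqref{err1},
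\[
\Xi:=U-\underline U=q+3\sigma+a\tilde\beta+c_2(T^2-S^2)+3\theta+o(1).
\]
By Lemma \ref{L-bump}$(b)$, $S^2\le C|S|\le C(\sigma+\tilde\beta)+o(1)$ in $\cR$. Fix $c_2$ so that $c_2S^2\le\sigma+\frac12a_0\tilde\beta+o(1)$. Since $|q|\le\sigma+\theta$, for small $\ell$ we obtain
\begin{equation}\label{Xi}
c\,(\sigma+\tilde\beta+T^2+\theta)\le\Xi\le C(\sigma+\tilde\beta+T^2+\theta)\quad\text{in }\cR.
\end{equation}
By Lemma \ref{L-bump}$(a)$, it follows that $\Xi\le C\theta$ in $\cR'$.

Let $\rho=\|e\|'\le1$. By Lemma \ref{L-geo}$(ii)$, $\|e\|\le C\theta^{1/k}\rho$, which is at most $\rho$ if $\theta_1$ is small. Let $G$ be the interior of $\cR\cap(\cR-e)$, and let $x\in\p G$. Both $x$ and $x+e$ lie in $\cR$, and one of them lies on $\p\cR$.

\noindent{\bf Case I:} one of the two points lies on $\{\sigma=0\}$. Since $|u|\le d$, Lemma \ref{L-bump}$(b)$ at the scale $h'$ and \eqref{err1} give
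\[
|U(x+e)-U(x)|\le\frac{|d(x+e)-d(x)|}{h}\le C\big(\theta+\tilde\beta(x)+o(1)\big)\rho\le C\rho\,\Xi(x).
\]

\noindent{\bf Case II:} one of them lies on another face. If $\theta_1$ is small, then one of $|Z|$, $|T|$, $\sigma$ is at least $\frac12$ at $x$. So $\Xi(x)\ge c$, by \eqref{Xi} and Lemma \ref{L-bump}$(a)$. By \eqref{H2},
\[
|U(x+e)-U(x)|\le CM\theta^{\gamma/k}\rho^\gamma\,\Xi(x).
\]

Thus $U(\cdot+e)-U\le\tau\,\Xi$ on $\p G$, where $\tau=C(1+M\theta^{\gamma/k})\rho^\gamma\ge\rho^\gamma$. The psh function $\Phi=(U(\cdot+e)+\tau\underline U)/(1+\tau)$ satisfies
\[
(1+\tau)(\Phi-U)=U(\cdot+e)-U-\tau\,\Xi.
\]
Hence $\Phi\le U$ on $\p G$, and $(\Phi-U)_+\le|U(\cdot+e)-U|$ in $G$.

The function $U+aS/\omega=q+a\tilde F$ is psh and bounded by $C$ in $\cR$. The translation changes $aS/\omega$ by at most $|e_s|/h\le\rho$, and its Euclidean length in the variables $(Z,W)$ is at most $\rho$. By Lemma \ref{L-tr}, $\|(\Phi-U)_+\|_{L^1(G)}\le C\rho^{1/2}$. Lemma \ref{L-stab} and \eqref{err2} now give $\Phi-U\le o(1)\rho^\gamma\le\theta\rho^\gamma$. Consequently,
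\[
U(\cdot+e)-U\le\tau\,\Xi+(1+\tau)\theta\rho^\gamma\le\tau(\Xi+2\theta)\quad\text{in }G.
\]
If $x$ and $x+e$ lie in $\cR'\cap\Omega$, then $x\in G$ and $\Xi(x)\le C\theta$. Therefore
\[
u(x+e)-u(x)\le C_*(1+M\theta^{\gamma/k})\,h'\rho^\gamma,
\]
where $C_*\ge1$ depends only on $n,k,a_0$. By continuity this holds on $\cR'$, and the two points can be interchanged. Take $M_1=2C_*$ and $C_*\theta_1^{\gamma/k}\le\frac12$.
\end{proof}

For $0<r\le1$ let $\cR_r=\{|Z|\le r,\ |T|\le r,\ 0\le\sigma\le1\}$. The next lemma is a comparison principle which puts no condition on the dependence of the test function on $Z$.

\begin{lemma}\label{L-lin}
Let $\phi(Z,T,\sigma)$ be smooth on $\C^{n-1}\times\R^2$ with $\phi_{\sigma\sigma}+\phi_{TT}\ge1$, and let $\vartheta>0$. There is $\kappa_0>0$, depending only on $\phi,\vartheta,n,k,a_0$, such that the following holds for $0<\kappa\le\kappa_0$ and for $\ell$ small depending on $\phi,\vartheta,\kappa$. For either choice of sign,
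\[
\sigma\pm q\ge\kappa\phi\ \text{ on }\p\cR_r\qquad\Longrightarrow\qquad\sigma\pm q\ge\kappa(\phi-\vartheta)\ \text{ in }\cR_r.
\]
\end{lemma}

\begin{proof}
Put $\hat\phi(Z,W)=\phi(Z,T,\hat\sigma)$. Then $\hat\phi=\phi+o(1)$, $\hat\phi_{W\overline W}\ge\frac14$, and $\hat\phi$ is bounded in $C^2(\cR)$ in terms of $\phi,n,k$.

For the minus sign, \eqref{err1} gives
\[
\sigma-q-\kappa\phi=-U+\Big(1-\frac a\omega\Big)\hat\sigma-\kappa\hat\phi+o(1).
\]
Apart from the term $o(1)$, the right-hand side is superharmonic in $W$ for fixed $Z$. The minimum principle on each slice proves the claim.

For the plus sign, the Cauchy--Schwarz inequality gives $H[\hat\phi](\xi)\ge\frac18|\xi_W|^2-C_\phi|\xi_Z|^2$. Take $\lambda(Z)$ from Lemma \ref{L-geo}$(iv)$ with $N=2(C_\phi+1)/\vartheta$, and let $\kappa_0=a_0/(\vartheta C_N)$. Define
\[
\Phi=-\Big(1+\frac a\omega\Big)\hat\sigma+\kappa\hat\phi+\frac{\kappa\vartheta}2(\lambda-1).
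\]
Then
\[
H[\Phi]\ge\Big(a+\omega-\frac{\kappa\vartheta C_N}{2}\Big)H[P_h]+\frac\kappa8I\ge\Big(\frac\kappa8-o(1)\Big)I,
\]
because the coefficient of $H[P_h]$ lies in $[0,2]$. By \eqref{err2}, $\MA(\Phi)\ge\MA(U)$ for small $\ell$. Also
\[
U-\Phi=\sigma+q-\kappa\phi+\frac{\kappa\vartheta}2(1-\lambda)+o(1).
\]
This is at least $-o(1)$ on $\p\cR_r$, hence in $\cR_r$ by (F1). The claim follows.
\end{proof}

\begin{lemma}\label{L-osc}
Let $M=2M_1$. There are constants $0<\eps\le\theta\le\theta_1$ and $\alpha\in(0,\alpha_0]$, depending only on $n,k,\eta,a_0$, such that $\nu:=\theta^\alpha\ge\frac12$ and the following holds for small $\ell$. If \eqref{H1} and \eqref{H2} hold for $(\ell,\omega)$, then \eqref{H1} holds for $(\theta\ell,\nu\omega)$, with some $a'\in[a_0,1]$ in place of $a$.
\end{lemma}

\begin{proof}
Let $x_*$ be the point with $Z=0$, $T=0$, $\sigma=1$. Choose $\tilde q=\pm q$ so that $\tilde q(x_*)\ge0$. On the top face $\{\sigma=1\}$ of $\cR_r$ we have $\|x-x_*\|\le Cr$, and $q-U$ is constant. By \eqref{H2}, we can fix $r\le\frac14$, depending only on $n,k,a_0$, such that $|q-q(x_*)|\le\frac12$ on this face. Thus
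\begin{equation}\label{faces}
\sigma+\tilde q\ge\tfrac12\ \text{ on the top of }\cR_r,\qquad\sigma\pm\tilde q\ge-\eps\ \text{ in }\cR,\qquad\sigma\pm\tilde q=0\ \text{ on }\{\sigma=0\}.
\end{equation}

Fix a smooth $\chi\ge0$ with $\chi=0$ for $|Z|\le\frac12$ and $\chi=1$ for $|Z|\ge1$. Put $L=\sinh(\pi/r)+2$ and
\begin{align*}
\phi_1&=\frac r\pi\sinh\frac{\pi\sigma}r\,\cos\frac{\pi T}r+\sigma^2-\frac{T^2}2-L\chi(Z/r),\\
\phi_2&=2\sigma^2-3\sigma-T^2-\chi(Z).
\end{align*}
Their Laplacians in $(\sigma,T)$ are $1$ and $2$. We have $\phi_1\le L$ on the top of $\cR_r$, $\phi_1\le-r^2/2$ on its sides, and $\phi_1\le0$ on its bottom. We have $\phi_2\le-1$ on the top and sides of $\cR$, and $\phi_2\le0$ on its bottom.

First choose $\theta\le\min\{\theta_1,r^2/8\}$ so that $|Z|\le r/2$ on $D_{h'}$ whenever $h'\le\theta h$. Then choose $\kappa\le\min\{\theta,1/(2L)\}$, smaller than the constants $\kappa_0$ for $\phi_1$ and $\phi_2$ with $\vartheta=\theta^2$, and such that $1-\kappa/5\ge\theta^{\alpha_0}$. Finally, define $\eps$ and $\alpha$ by
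\[
\eps=\frac{\kappa r^2}2,\qquad\nu=\theta^\alpha=1-\frac\kappa5.
\]

By \eqref{faces}, $\sigma+\tilde q\ge\kappa\phi_1$ on $\p\cR_r$ and $\sigma-\tilde q\ge\eps\phi_2$ on $\p\cR$. In $\cR'=\cR(\theta\ell,\nu\omega)$ we have $\phi_1\ge\sigma/2-\theta^2$ and $\phi_2\ge-3\sigma-\theta^2$. Since $3\eps\le\kappa/10$, two applications of Lemma \ref{L-lin} give
\[
-\Big(1-\frac\kappa2\Big)\sigma-2\kappa\theta^2\le\tilde q\le\Big(1+\frac\kappa{10}\Big)\sigma+2\kappa\theta^2\quad\text{in }\cR'.
\]
The two slopes differ by $2\nu$, and $2\kappa\theta^2\le\eps\nu\theta$. So $|q-b\sigma|\le\nu\sigma+\eps\nu\theta$ for some constant $b$. Multiplying by $h$, we obtain \eqref{H1} for $(\theta\ell,\nu\omega)$ with $a'=a-b\omega$. Since $-u/d\in[a_0,1]$, we may replace $a'$ by the nearest point of $[a_0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-loc}]
Fix the constants of Lemma \ref{L-osc}, and fix $\ell_*<1$ so that Lemmas \ref{L-hol} and \ref{L-osc} apply for $\ell\le\ell_*$. By \eqref{hyp}, condition \eqref{H1} holds for every pair $(\ell,1)$ with $a=1$. Condition \eqref{H2} holds for $(\ell_*,1)$ with some large $M$ controlled by the data. Applying Lemma \ref{L-hol} with $\nu=1$ a controlled number of times, we reach a pair $(\ell_0,1)$ for which \eqref{H2} holds with $M=2M_1$.

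Put $\ell_j=\theta^j\ell_0$ and $\omega_j=\theta^{j\alpha}\ge\ell_j^{\alpha_0}$. By Lemmas \ref{L-hol} and \ref{L-osc} and induction, \eqref{H1} and \eqref{H2} hold for all $(\ell_j,\omega_j)$, with $M=2M_1$ and some $a_j\in[a_0,1]$. Evaluating \eqref{H1} at the point $(0,\ell_{j+1})$ gives $|a_j-a_{j+1}|\le C\omega_j$. So $a_j\to a$, and $|u+ad|\le C\omega_j\ell_j$ in $\cR(\ell_j,\omega_j)$. Since $\omega_j\ge\ell_j$, Lemma \ref{L-geo}$(i)$ shows that this box contains $\overline\Omega\cap B_{c_\Omega\ell_j}$. The estimate follows.
\end{proof}

We record two consequences of \eqref{bd}. Since $u=0$ on $\p\Omega$, we have $L_p(x)=-a(p)\,\mathbf n_p\cdot(x-p)$ for some number $a(p)$. Comparing $L_p$ and $L_{p'}$ on a ball in $\Omega$ whose radius and distance from $p$ are comparable to $|p-p'|$, we get
\begin{equation}\label{Lp}
|DL_p-DL_{p'}|\le C|p-p'|^\alpha.
\end{equation}
In particular, $-u/\delta$ tends to $a(p)$ at each $p\in\p\Omega$, at a uniform rate.

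\begin{proof}[Proof of \eqref{bd} in Theorems \ref{T2} and \ref{T3}]
By Lemma \ref{L-init}, a constant multiple of $u$ satisfies \eqref{hyp} at every $p$, with a uniform $a_0$. Since $d$ is smooth, Theorem \ref{T-loc} gives \eqref{bd} with an exponent depending on $a_0$. By the remark above, in a ball of uniform radius about each $p$, another multiple of $u$ satisfies \eqref{hyp} with $a_0=\frac12$. A second application of Theorem \ref{T-loc} gives \eqref{bd} with $\alpha=\alpha(n,k,\eta)$.
\end{proof}

\subsection{Global $C^{1,\alpha}$ estimate}
We pass to the interior by second differences, following Bedford and Taylor \cite{BT}. A one-sided bound is enough.

\begin{lemma}\label{L-sec}
Let $0<\alpha<1$, and let $u$ be continuous and subharmonic in $B_{4r}$. Suppose that $|u-L|\le Kr^{1+\alpha}$ for an affine function $L$, and that
\begin{equation}\label{sec}
u(x+e)+u(x-e)-2u(x)\le K|e|^{1+\alpha}
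\end{equation}
whenever $x\pm e\in B_{4r}$. Then $|Du-DL|\le CKr^\alpha$ and $[Du]_{C^\alpha}\le CK$ in $B_r$, where $C=C(n,\alpha)$.
\end{lemma}

\begin{proof}
We may assume $r=K=1$ and $L=0$. Average \eqref{sec} over $|e|=2\varrho$. By Jensen's formula, the measure $\Delta u$ of $B_\varrho(x)$ is at most $C\varrho^{2n-1+\alpha}$, for $x\in B_2$ and $\varrho\le1$. Hence the Newtonian potential of $\Delta u|_{B_2}$ is bounded in $C^{1,\alpha}$. It differs from $u$ in $B_2$ by a bounded harmonic function.
\end{proof}

\begin{proof}[Proof of the global estimate in Theorems \ref{T2} and \ref{T3}]
Let $\psi=f^{1/n}\in C^{1,\alpha}(\overline\Omega)$, and let $G=\{x\in\Omega:x\pm e\in\Omega\}$. If $x\in\p G$, then one of the points $x$, $x\pm e$ lies on $\p\Omega$. By \eqref{bd} at that point, \eqref{sec} holds on $\p G$. Suppose $\Omega\subset B_R$, and put
\[
\Phi(x)=\tfrac12\big(u(x+e)+u(x-e)\big)+C|e|^{1+\alpha}\big(|x|^2-R^2-1\big).
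\]
For large $C$ we have $\Phi\le u$ on $\p G$ and, by (F2),
\[
\MA(\Phi)\ge\Big(\tfrac12\big(\psi(x+e)+\psi(x-e)\big)+C|e|^{1+\alpha}\Big)^n\ge\psi^n.
\]
By (F1), $\Phi\le u$ in $G$. So \eqref{sec} holds throughout $G$, with a controlled $K$.

Given $x\in\Omega$, let $p$ be a nearest boundary point. Apply Lemma \ref{L-sec} in $B_{\delta(x)}(x)$ with $L=L_p$. It gives $|Du(x)-DL_p|\le C\delta(x)^\alpha$, and $|Du(x)-Du(y)|\le C|x-y|^\alpha$ when $|x-y|<\delta(x)/4$. If instead $|x-y|\ge\frac14\max\{\delta(x),\delta(y)\}$, the latter bound follows from the former and \eqref{Lp}.
\end{proof}

\section{Necessity of the conditions}\label{S5}

In this section $\Omega$ is any smooth bounded pseudoconvex domain.

\begin{lemma}\label{L-nec}
Suppose that $f\ge c\,\delta^m$ and that the solution of \eqref{DP} satisfies \eqref{bd} with $\alpha\in(0,1)$. In a chart at $p$, let $A$ be an invertible complex linear map with $|P(AZ)|\le C_1h$ for $|Z|\le1$. If $h$ and $\|A\|$ are small, then
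\[
h^m|\det A|^2\le Ch^{n-2+\alpha},
\]
where $C$ is independent of $h$ and $A$, and is uniform over charts with uniform bounds.
\end{lemma}

\begin{proof}
Put $U(Z,W)=h^{-1}u\big(AZ,h(C_1+3+W)\big)$ on $\{|Z|<1,\ |W|<1\}$. On this set $d$ is comparable to $h$. So $|U|\le C$, and
\[
\MA(U)\ge\Lambda:=c\,h^{m+2-n}|\det A|^2.
\]
By (F2),
\[
\sum_{j<n}U_{Z_j\overline Z_j}+h^{-\alpha}U_{W\overline W}\ge n(h^{-\alpha}\Lambda)^{1/n}.
\]
Apply \eqref{bd} at the boundary point $(AZ,P(AZ))$. It shows that, for fixed $Z$, the function $U$ differs by at most $Ch^\alpha$ from a real affine function of $W$. Hence the left-hand side above, tested against a fixed cut-off function, is bounded. Thus $\Lambda\le Ch^\alpha$.
\end{proof}

Taking $A=A_h$ and using Lemma \ref{L-geo}$(v)$, we obtain the converse statement in Theorem \ref{T3}.

\begin{proof}[Proof of Theorem \ref{T1}]
Sufficiency is contained in Theorem \ref{T2}. Conversely, suppose that $u\in C^{1,\alpha}(\overline\Omega)$. Then Lemma \ref{L-nec} applies with $m=0$.

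Suppose that the Levi form at $p$ has a kernel of dimension at least two. Write $z=(z',z'')$, where the $z'$-plane $\C^2$ lies in the kernel. Adding holomorphic polynomials in $z$ to $w$, we remove the pluriharmonic terms of degrees two and three from $P$. Then
\[
P=\Gamma(z')+O\big(|z'|^4+|z'|^2|z''|+|z''|^2\big),
\]
where $\Gamma$ is a cubic form without pluriharmonic terms. At the boundary point with $z''=0$ and $t=0$, each unit vector $\xi'\in\C^2$ extends to a complex tangent vector $(\xi',0,\xi_w)$ with $\xi_w=O(|z'|^2)$. By pseudoconvexity, $H[\Gamma](\xi')\ge-C|z'|^2$ at $z'$. As $H[\Gamma]$ is real linear in $z'$, it vanishes, and so $\Gamma=0$.

Therefore Lemma \ref{L-nec} applies to $A=\diag(h^{1/4},h^{1/4},h^{1/2},\dots,h^{1/2})$. Since $|\det A|^2=h^{n-2}$, we get $1\le Ch^\alpha$, which is false for small $h$. So the corank is at most one.

Now let $j\ge2$ be an integer, and suppose that the type of $p$ is at least $j$, possibly infinite. By Lemma \ref{L-A1}$(b)$, there is a chart in which $|P|\le C(|z_1|^j+|z_2|^2+\dots+|z_{n-1}|^2)$. Lemma \ref{L-nec} with $A=\diag(h^{1/j},h^{1/2},\dots,h^{1/2})$ gives $h^{2/j}\le Ch^\alpha$. Hence $j\le2/\alpha$. By Lemma \ref{L-A1} the type is an integer when it is finite, so every boundary point has type at most $2/\alpha$.
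\end{proof}

\section{Pluricomplex Green function}\label{S6}

Take the pole to be $0\in\Omega$. By definition, $g$ is the supremum of the negative psh functions $v$ in $\Omega$ with $v\le\log|x|+O(1)$. By \cite{Dem}, $g$ belongs to this class, is continuous on $\overline\Omega\setminus\{0\}$, vanishes on $\p\Omega$, and satisfies $\MA(g)=0$ away from $0$. We replace translations by linear maps fixing the pole; compare \cite{NPT}.

\begin{proof}[Proof of Theorem \ref{T4}]
Condition \eqref{vol} holds with $m=n$ and $\eta=1$. By Lemma \ref{L-lip} and Hopf's lemma, $c\,\delta\le-g\le C\delta$ near $\p\Omega$.

Let $G\subset\Omega$ be open with $0\in G$. Suppose that $\Phi\in C(\overline G\setminus\{0\})$ is negative and psh in $G$, that $\Phi\le\log|x|+O(1)$, and that $\Phi\le g$ on $\p G$. Then $\Phi\le g$ in $G$. Indeed, $\max\{\Phi,g\}$, extended by $g$ outside $G$, is a competitor in the definition of $g$.

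Let $B$ be a small complex matrix. Apply this observation to $\Phi(x)=g(x+Bx)-C\|B\|$ on $G=\{x\in\Omega:x+Bx\in\Omega\}$. We get $g(x+Bx)-g(x)\le C\|B\|$. Given $x\ne0$ and $e$, there is $B$ with $Bx=e$ and $\|B\|=|e|/|x|$. So $g$ is Lipschitz up to the boundary away from $0$. Theorem \ref{T-loc}, applied twice as in Section \ref{S4}, shows that $g$ satisfies \eqref{bd} near $\p\Omega$ with $\alpha=\alpha(n,k)$.

Now apply the observation to
\[
\Phi(x)=\tfrac12\big(g(x+Bx)+g(x-Bx)\big)-C\|B\|^{1+\alpha}\quad\text{on }G=\{x\in\Omega:x\pm Bx\in\Omega\}.
\]
It follows that $g(x+e)+g(x-e)-2g(x)\le C(|e|/|x|)^{1+\alpha}$ whenever the three points lie in $\Omega$ and $|e|/|x|$ is small. Lemma \ref{L-sec} and \eqref{Lp} complete the proof as before.
\end{proof}

\appendix
\section{Model polynomials}

We prove Lemma \ref{L-geo}. It suffices to find charts and maps $A_h$ satisfying $(i)$, $(ii)$ and $(v)$, and a compact set $\mathcal M$ of psh polynomials of degree at most $k$, depending only on $n$ and $k$, with the following two properties.
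\begin{itemize}
\item[(M1)] Every sequence $P_h$ with $h\to0$ and arbitrary base points $p$ has a subsequence converging in $C^2_{\rm loc}$ to an element of $\mathcal M$.
\item[(M2)] For each $P_*\in\mathcal M$ and each $N$, there are a smooth $\lambda:\overline B_2\to[0,1]$ and $C>0$ with $H[\lambda+CP_*]>NI$ on $\overline B_2$.
\end{itemize}
Indeed, (M1) gives $(iii)$. The inequality in (M2), with $N+1$ in place of $N$, is stable under $C^2$ perturbations of $P_*$. By compactness, finitely many pairs $(\lambda,C)$ serve all $P_h$ with $h$ small. By $(iii)$ we may replace each $C$ by the largest one, and $(iv)$ follows.

For a polynomial, $\|\cdot\|$ denotes the sum of the absolute values of its coefficients.

\subsection{Corank one}
Write $z=(z_1,z'')$, and let $k$ be even. At a pseudoconvex point of corank at most one there is a chart in which
\begin{equation}\label{nf}
P=|z''|^2+Q(z_1)+\re\big(z''\cdot R(z_1)\big)+O\big(|z_1|^{k+1}+|z''||z_1|^{\frac k2+1}+|z''|^2|z|\big).
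\end{equation}
Here $Q$ and the components of $R$ are polynomials in $z_1,\bar z_1$ without harmonic terms, of degrees at most $k$ and $k/2$ respectively. This is the normal form of \cite{Ca89,Cho}. To obtain it, first diagonalise the Levi form. Then, for $j=2,\dots,k$ in turn, remove the terms $\bar z''z_1^{j-1}$ by a substitution $z''\mapsto z''+cz_1^{j-1}$ (when $j\ge3$), and the pluriharmonic terms of degree $j$ by adding a holomorphic form of degree $j$ to $w$. Neither step changes terms of lower degree.

Put $J(\tau)=\|Q(\tau\,\cdot)\|+\|R(\tau\,\cdot)\|^2$. This is a polynomial in $\tau$ with nonnegative coefficients and with degrees between $2$ and $k$. If $J\ne0$, define
\[
J(\tau(h))=h,\qquad A_h=\diag\big(\tau(h),h^{1/2},\dots,h^{1/2}\big).
\]
Then $\theta^{1/2}\le\tau(\theta h)/\tau(h)\le\theta^{1/k}$ for $\theta\le1$, which gives $(ii)$. Let $\mathcal M$ consist of the polynomials $Q_*(Z_1)+|Z''|^2$, where $Q_*$ is subharmonic, has degree at most $k$ and no harmonic terms, and $\|Q_*\|=1$.

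\begin{lemma}\label{L-A1}
$(a)$ Property {\rm(M1)} holds along any sequence of uniformly bounded charts \eqref{nf} with $J(1)\ge c>0$.

$(b)$ If $J=0$, the type of $p$ exceeds $k$. Otherwise it equals the order of vanishing of $J$ at $0$. If the type is at least $j$ and $k\ge j$, then $|P|\le C(|z_1|^j+|z''|^2)$.
\end{lemma}

\begin{proof}
$(a)$ We have $\tau(h)\le Ch^{1/k}$. By Taylor's formula, the remainder in \eqref{nf} contributes $O(h^{1/k})$ to $P_h$ in $C^2_{\rm loc}$. So a subsequence converges to
\[
P_*=|Z''|^2+Q_*(Z_1)+\re\big(Z''\cdot R_*(Z_1)\big),\qquad\|Q_*\|+\|R_*\|^2=1.
\]
The defining functions $h^{-1}F(A_hZ,hT)-S$ of the rescaled domains converge in $C^2_{\rm loc}$ to $P_*(Z)-S$. By pseudoconvexity, $P_*$ is psh. Thus $(P_*)_{1\bar1}$ is nonnegative and affine in $Z''$, which forces $R_*$ to be harmonic. Hence $R_*=0$ and $P_*\in\mathcal M$.

$(b)$ If $J=0$, both assertions are clear from \eqref{nf}. Otherwise let $l\le k$ be the order of vanishing of $J$. Part $(a)$ at the fixed point $p$ shows that
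\[
P=|z''|^2+Q_l(z_1)+o\big(|z''|^2+|z_1|^l\big),
\]
where $Q_l$ is homogeneous of degree $l$, subharmonic and not harmonic. The $z_1$-axis has contact of order $l$. For any holomorphic curve $(z(\zeta),w(\zeta))$ through $0$, put
\[
N=\min\{l\operatorname{ord}z_1,\ 2\operatorname{ord}z'',\ \operatorname{ord}w\}.
\]
The part of degree $N$ of $F-s$ along the curve is nonzero. Indeed, if $z_1$ or $z''$ attains the minimum, then its Laplacian is a nonzero sum of nonnegative terms, and otherwise it is the leading term of $-\re w$. Since $N$ is at most $l$ times the multiplicity of the curve, the type equals $l$. The bound for $P$ follows.
\end{proof}

Now let $\Omega$ have type at most $k$ and corank at most one. The $n-2$ largest Levi eigenvalues are bounded below, so the charts are uniformly bounded. Also $\|Q\|\ge c_\Omega$, since otherwise a limit of charts would give a curve with contact of order greater than $k$. Hence $c_\Omega h^{1/2}\le\tau(h)\le C_\Omega h^{1/k}$. This gives $(i)$ and $(v)$, and (M1) follows from Lemma \ref{L-A1}.

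For (M2), note that $\{\Delta Q_*=0,\ |Z_1|\le2\}$ is a compact set of zero area. Take a cut-off function equal to $1$ near this set, with support of very small area. A multiple of its logarithmic potential, plus $\frac12$, is a smooth subharmonic function $\lambda(Z_1)$ with values in $[0,1]$ on $\overline B_2$, and with $\lambda_{1\bar1}>N$ near the set. Then (M2) holds for large $C$.

\subsection{Convex domains}
Use unitary charts, so that $P\ge0$ is convex. Let $\Pi$ be the Taylor polynomial of $P$ of degree $k$. For a unit vector $v\in\C^{n-1}$ put $M_v(r)=\max_{|\zeta|\le r}P(\zeta v)$.

No complex line has contact of order greater than $k$. By compactness, the polynomial $\Pi(\zeta v)=\sum c_{ij}\zeta^i\bar\zeta^j$ has norm at least $c_\Omega$. So, for small $r$, $M_v(r)$ is comparable to $\sum|c_{ij}|r^{i+j}$ with universal constants, where $2\le i+j\le k$. For small $h$, the set $K_h=K_{p,h}=\{rv:M_v(r)\le h\}$ is convex and circled, and
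\[
B_{c_\Omega h^{1/2}}\subset K_h\subset B_{C_\Omega h^{1/k}},\qquad\theta K_h\subset K_{\theta h}\subset C\theta^{1/k}K_h\quad(0<\theta\le1).
\]
The John ellipsoid of $K_h$ is circled by uniqueness. So it equals $A_h\overline B_1$ with $A_h$ complex linear, and $A_h\overline B_1\subset K_h\subset A_h\overline B_{2n}$. This proves $(i)$, $(ii)$ and $(v)$.

The difference $P_h-h^{-1}\Pi(A_h\,\cdot)$ is $O(h^{1/k})$ in $C^2_{\rm loc}$. Hence (M1) holds for the compact set $\mathcal M$ of convex polynomials $P_*\ge0$ of degree at most $k$ with
\[
P_*(0)=0,\qquad P_*\le1\ \text{ on }B_1,\qquad\max_{|\zeta|\le2n}P_*(\zeta v)\ge1\ \text{ for all }|v|=1.
\]

It remains to prove (M2). If $P_*$ is affine on a segment, then it is affine on the whole line. Being nonnegative, it is constant there, and by convexity it is constant on all parallel lines. These directions form a real subspace $E$ which contains no complex line. Let $\pi$ be the orthogonal projection onto $E^\perp$. Then $P_*=P_*\circ\pi$, the restriction of $P_*$ to $E^\perp$ is strictly convex, and $H[|\pi Z|^2]\ge c_*I$ for some $c_*>0$.

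Given $r>0$, strict convexity provides $\eps>0$ such that
\[
P_*(y)-P_*(x)-DP_*(x)\cdot(y-x)\ge\eps\big(|y-x|^2-r^2\big)\quad\text{for }x,y\in E^\perp\cap\overline B_3.
\]
Let $\Gamma$ be the supremum of the tangent affine functions of $P_*(y)-\eps|y|^2$ at the points of $E^\perp\cap\overline B_3$. Then $\Gamma$ is convex, and
\[
\lambda=\frac{\Gamma\circ\pi-P_*+\eps|\pi Z|^2}{\eps r^2}
\]
takes values in $[0,1]$ on $\overline B_3$. It satisfies $H[\lambda+P_*/(\eps r^2)]\ge c_*r^{-2}I$. Mollify $\Gamma$, replace $\lambda$ by $(\lambda+1)/3$, and take $r$ small. This proves (M2), and with it Lemma \ref{L-geo}.

\end{document}
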